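\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\T}{\mathcal T}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\sM}{\mathsf M}
\newcommand{\sn}{\mathsf n}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{On the initial boundary value problem for the Einstein vacuum equations with geometric boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}
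\maketitle

\begin{abstract}
We prove local existence, geometric uniqueness and stability for the Einstein vacuum equations with a timelike boundary, for boundary data which are pointwise functions of the two fundamental forms of the foliated boundary. In the basic case the data are the lapse of the boundary, the conformal classes of its cross sections, and one linear combination of the components of its second fundamental form. No maximality, orthogonality, convexity or smallness is assumed. The cosmological constant is arbitrary, and so is the spacetime dimension, from four on. With unit lapse the data are canonically attached to a spacetime and its initial hypersurface, and they classify solutions near that hypersurface up to isometry. The reduced system in wave gauge carries two surface waves, which we arrange to have different speeds, both less than the speed of light. We show that such a system satisfies the same energy estimate as the Neumann problem, so that the nonlinear equations can be solved by Picard iteration.
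\end{abstract}

\section{Introduction}

Near a spacelike hypersurface $\Sigma$, a solution of the Einstein vacuum equations (EVE)
\begin{equation}\label{EVE}
\Ric(g)=\kappa g,\qquad \kappa\in\R,
\end{equation}
is described by two tensors on $\Sigma$. Suppose that $\dim\Sigma=n+1$, and that a Riemannian metric $h$ and a symmetric $2$-tensor $k$ satisfy the constraint equations
\begin{equation}\label{constraints}
R_h-|k|^2+(\tr k)^2=n\kappa,\qquad \dv k-d\tr k=0 .
\end{equation}
By the theorem of Choquet-Bruhat \cite{CB}, they are the fundamental forms of $\Sigma$ in a solution of \eqref{EVE}, which is unique near $\Sigma$ up to isometry. A gauge is needed to prove this, but not to state it.

This paper is about the corresponding statement for spacetimes which also have a timelike boundary $\T$, meeting $\Sigma$ along a compact manifold $S$. Such boundaries occur in numerical relativity, at Anti-de Sitter infinity, and in the study of gravity in a cavity. Well-posed problems were first found by Friedrich \cite{Fr95} at conformal infinity, and by Friedrich--Nagy \cite{FN} at finite distance. A second approach, in wave coordinates, is due to Kreiss--Reula--Sarbach--Winicour \cite{KRSW}. See \cite{ST} for a survey.

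Fournodavlos and Smulevici \cite{FS} treated the problem in the maximal gauge. For $n=2$, $\kappa=0$ and initial data with $\tr k=0$ near $S$, they construct a solution for which $\T$ has unit lapse, the cross sections of $\T$ have prescribed conformal classes $[q_t]$, and the maximal slices through these sections are orthogonal to $\T$. The last condition involves the solution in the interior, and their uniqueness statement concerns the reduced equations. They leave open the geometric uniqueness problem of Friedrich \cite{Fr09}, which is to decide from the data whether two solutions are isometric. The main results in this direction are the following.
\begin{itemize}
\item Existence and geometric uniqueness hold for totally geodesic and for umbilic boundaries \cite{FS2,FS3}. These conditions contain no free function.
\item Kreiss and Winicour \cite{KW} state an existence and uniqueness theorem for data consisting of a conformal class of rank two metrics on $\T$ and one component of the second fundamental form. The rest of the boundary metric is not prescribed. The data are given in wave coordinates that satisfy Neumann conditions, so the parametrisation of $\T$ depends on the solution in the interior.
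\item An and Anderson obtain geometric uniqueness after coupling the metric to a gauge field \cite{AA20}. By the Nash--Moser method, they prove well-posedness for the induced metric as datum, under a convexity assumption on the Brown--York tensor which cannot be dropped \cite{AAI}. They also prove it for twisted Dirichlet data \cite{AAII}. These involve the bulk volume form, and are not invariant under diffeomorphisms fixing $\T$.
\item The conformal class of $\T$ together with its mean curvature was proposed in \cite{AA21} and studied in \cite{AAIII}. Liu--Reall--Santos--Wiseman \cite{LRSW} showed that this problem is ill-posed when linearised at a round cylinder in Minkowski space. For its behaviour at an umbilic background see \cite{AAG}.
\end{itemize}
In \cite[\S1]{AAIII}, An and Anderson record as open the question whether some choice of boundary data, formed from the two fundamental forms of $\T$, is well-posed in full generality. We give such a choice, for a boundary equipped with a foliation.

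Fix $n\ge2$ and real numbers $z,\mu$ with
\begin{equation}\label{param}
0\le z<1,\qquad \mu>1,\qquad \mu(n-1+z)\neq n .
\end{equation}
For example, $z=0$, $\mu=3$ is allowed for every $n$. Let $\Sigma$ be an $(n+1)$-manifold with compact boundary $S$, and put $\T=[0,\delta)\times S$ and $S_t=\{t\}\times S$. Given a Lorentzian metric $\sigma=-\Phi^2dt^2+q_t$ on $\T$, let
\begin{equation}\label{class}
[\sigma]=\{-\Omega^{2z}\Phi^2dt^2+\Omega^2q_t\ :\ \Omega\in C^\infty(\T),\ \Omega>0\}.
\end{equation}
For $z=0$, to give $[\sigma]$ is to give the lapse $\Phi$ and the conformal classes $[q_t]$, as in \cite{FS}. A \emph{data set} $\mathcal D=(h,k,\omega,[\sigma],f)$ consists of a solution of \eqref{constraints} on $\Sigma$, a function $\omega$ on $S$, a class \eqref{class}, and a function $f$ on $\T$. All objects in this paper are smooth up to the boundary.

Let $g$ be a Lorentzian metric on a neighbourhood of $\Sigma=\{0\}\times\Sigma$ in $[0,\delta)\times\Sigma$, with $\Sigma$ spacelike, $\T$ timelike, and $t$ increasing to the future. Let $N$ be the outward unit normal of $\T$, and $\chi(X,X')=g(D_XN,X')$ its second fundamental form. Let $q$ be the metric induced on $S_t$, and $u$ the future unit normal of $S_t$ in $\T$. We call $g$ a \emph{development} of $\mathcal D$ if it solves \eqref{EVE} and the following hold.
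\begin{itemize}
\item The fundamental forms of $\Sigma$ are $(h,k)$.
\item On $S$ we have $u=\cosh\omega\,\sn_0+\sinh\omega\,\sn_1$, where $\sn_0$ is the future unit normal of $\Sigma$ and $\sn_1$ is the outward unit normal of $S$ in $\Sigma$.
\item The metric induced on $\T$ belongs to $[\sigma]$, and
\begin{equation}\label{scalar}
\tr_q\chi-\mu\,\chi(u,u)=f\quad\text{on }\T .
\end{equation}
\end{itemize}
The form of \eqref{scalar} is taken from \cite{KW}, where $\mu=2$. Rescalings such as \eqref{class} appear in the physics literature in \cite{HM}.

An \emph{approximate development} is defined in the same way, with \eqref{EVE} weakened to $\Ric(g)-\kappa g=O(t^\infty)$. Here $O(t^\infty)$ means vanishing to infinite order at $t=0$. We say that $\mathcal D$ satisfies the \emph{corner conditions} if it has an approximate development. By Proposition \ref{prop:corner}, these conditions fix the Taylor series of $[q_t]$ at $t=0$ in terms of the other data, and impose nothing else.

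\begin{theorem}\label{main}
Assume \eqref{param}, and let $\mathcal D$ be a data set.
\begin{enumerate}
\item[(i)] $\mathcal D$ has a development if and only if it satisfies the corner conditions.
\item[(ii)] Any two developments of $\mathcal D$ are isometric on neighbourhoods of $\Sigma$, by a diffeomorphism which is the identity on $\Sigma$ and on $\T$.
\item[(iii)] Let $\Sigma$ be compact, and let $\mathcal D_j\to\mathcal D$ in $C^\infty$, all satisfying the corner conditions. Then there are $T>0$ and, for large $j$, developments $g_j$ of $\mathcal D_j$ and $g$ of $\mathcal D$ on $[0,T]\times\Sigma$, with $g_j\to g$ in $C^\infty$.
\end{enumerate}
\end{theorem}

For $z=0$ and $\Phi=1$ the data involve no choices. Consider any solution of \eqref{EVE} lying to the future of a spacelike hypersurface $\Sigma$, with a timelike boundary that meets $\Sigma$ along a compact manifold $S$. The geodesics of the boundary metric normal to $S$ put this metric in the form $-dt^2+q_t$, for small $t$. We call the resulting $(h,k,\omega,[q_t],f)$ the \emph{canonical data} of the solution.

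\begin{corollary}\label{cor}
Fix $\mu>1$ with $\mu\ne n/(n-1)$. Two such solutions are isometric near their initial hypersurfaces, by a map taking $\Sigma$ to $\Sigma'$, if and only if some diffeomorphism $\Sigma\to\Sigma'$ identifies their canonical data for small $t$. Every $(h,k,\omega,[q_t],f)$ satisfying the constraints and the corner conditions occurs, for small $t$, as canonical data.
\end{corollary}

\begin{remark}
For $n=2$, $z=0$, $\Phi=1$, the intrinsic boundary data are those of \cite{FS}. The hypothesis $\tr k=0$ is removed and the angle at the corner is arbitrary. The condition on the maximal slices is replaced by the local condition \eqref{scalar}, which contains a further free function. In this way we obtain all solutions, and each of them once. We do not construct a maximal foliation.
\end{remark}

\begin{remark}
The boundary data are invariant under all diffeomorphisms fixing $\T$. They do refer to the foliation of $\T$, which in Corollary \ref{cor} is determined by $S$. So we do not compare data posed on different initial hypersurfaces, and all statements are local in time. The absence of a shift in $\sigma$ is no restriction, since a prescribed shift is removed by following the normal flow.
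\end{remark}

\begin{remark}
The conformal--mean curvature problem is the limiting case $(z,\mu)=(1,1)$ of \eqref{param}. Thus there are well-posed conditions arbitrarily close to the ill-posed one of \cite{LRSW}. We make no claim about the other values excluded by \eqref{param}.
\end{remark}

In Section \ref{sec:fram} we reduce the problem to a system of wave equations, and put its boundary conditions in a normal form. They do not satisfy the uniform Kreiss--Lopatinskii condition, because of glancing waves and two surface waves. These phenomena are discussed for model systems in \cite{KOP}. The surface waves have squared speeds $(n-1+z)/n$ and $1/\mu$, and \eqref{param} says that these are distinct and less than one.

The main new step is the energy estimate of Proposition \ref{prop:model}, in Section \ref{sec:ex}. The boundary operator, applied to the solution in the interior, solves a Dirichlet problem. This gives wave equations on $\T$ for two scalars, whose sources seem to lack half a derivative. We recover it from Green's identity. We then pass from the boundary to the interior by an elliptic estimate, which is available because the surface waves are slower than light. In Section \ref{sec:EVE} we check that the reduced solution solves the EVE. Uniqueness and stability are proved in Section \ref{sec:uniq}.

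\section{Framework}\label{sec:fram}

We fix a collar of $S$ in $\Sigma$, with points $(y,x)$, $y\in S$, $x\le0$, so that $\T=\{x=0\}$. We also fix a cutoff $\rho(x)$, supported in the collar and equal to $1$ near $x=0$. Repeated indices $A,B=1,\dots,n$ are summed.

\subsection{Boundary data and corner conditions}

The class $[\sigma]$ is equivalent to the pair formed by $[q_t]$ and the densitised lapse $\tilde\Phi=\Phi\,(\mathrm{vol}_{q_t})^{-z/n}$.

\begin{proposition}\label{prop:corner}
\begin{enumerate}
\item[(a)] Let $(h,k)$ satisfy \eqref{constraints}, and let $\omega,\tilde\Phi,f$ be arbitrary. There is a family $[q_t]$ for which the corner conditions hold. They hold for another family if and only if it has the same Taylor series at $t=0$.
\item[(b)] If $g_1,g_2$ are approximate developments of the same data set, there is a diffeomorphism $\Psi$ between neighbourhoods of $\Sigma$, equal to the identity on $\Sigma$ and $\T$, with $\Psi^*g_2-g_1=O(t^\infty)$.
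\item[(c)] In the situation of Theorem \ref{main}(iii), there are approximate developments $\bar g_j\to\bar g$ in $C^\infty$ on a common slab.
\end{enumerate}
\end{proposition}

\begin{proof}
Extend $\Sigma$, $h$ and $k$ across $S$ to an open manifold $\tilde\Sigma$. For a metric $\hat g=-ds^2+h_s$, the spatial components of \eqref{EVE} express $\partial_s^2h_s$ in terms of $h_s$, $\partial_sh_s$ and spatial derivatives. They therefore determine the Taylor series of $h_s$ at $s=0$. Sum this series by Borel's lemma. By \eqref{constraints} and the contracted Bianchi identity, the other components of $\Ric(\hat g)-\kappa\hat g$ also vanish to infinite order on $\Sigma$. In Gaussian coordinates, every approximate development has the same Taylor series as $\hat g$ at the points of $\Sigma$.

Next we look for the boundary, as a map $X$ from $\T$ to $\R\times\tilde\Sigma$ which is the inclusion on $S$. Let $\sn_0$ be the normalised projection of $\partial_s$ to the normal plane of $X(S_t)$, and complete it to an orthonormal basis $(\sn_0,\sn_1)$ of that plane, extending the one on $S$. Write
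\[
u=\cosh\vartheta\,\sn_0+\sinh\vartheta\,\sn_1,\qquad N=\sinh\vartheta\,\sn_0+\cosh\vartheta\,\sn_1 .
\]
Then $-\chi(u,u)=\hat g(D_uu,N)=u(\vartheta)+\hat g(D_u\sn_0,\sn_1)$. Hence the conditions that $X^*\hat g$ have zero shift and densitised lapse $\tilde\Phi$, and that \eqref{scalar} hold, read
\begin{equation}\label{formal}
\partial_tX=\ell u,\qquad \partial_t\vartheta=-\hat g(D_t\sn_0,\sn_1)+\frac{\ell}{\mu}(f-\tr_q\chi),\qquad \ell=\tilde\Phi\,(\mathrm{vol}_q)^{z/n},
\end{equation}
where $q$ is the metric of $X(S_t)$. The quantities $\ell$, $u$ and $\tr_q\chi$ depend on $X$, $\vartheta$ and the $y$-derivatives of $X$. The term $D_t\sn_0$ involves $\partial_tX$ and $\partial_y\partial_tX$, which we replace using the first equation. The right-hand sides then contain no $t$-derivatives. So \eqref{formal}, with $\vartheta=\omega$ at $t=0$, has exactly one formal power series solution. It depends on $\hat g$ only through its Taylor series on $S$.

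Let $\exp$ be the exponential map of an auxiliary Riemannian metric. Write the formal solution as $X(t,y)=\exp_y\Xi(t,y)$ and sum $\Xi$ by Borel's lemma. Using the product structure of the collar, put
\[
\Psi_0(t,p)=\exp_p\big(\rho(x)\,\Xi(t,y)+(1-\rho(x))\,t\,\partial_s\big),\qquad p\in\Sigma .
\]
This map is the identity on $\Sigma$, equals $X$ on $\T$, and has $\partial_t(s\circ\Psi_0)>0$ on $\Sigma$. It is thus an embedding near $\Sigma$. The metric $\Psi_0^*\hat g$ has the required properties, except that the shift, $\tilde\Phi$ and $f$ are correct only up to $O(t^\infty)$. We correct the induced metric by adding an $O(t^\infty)$ tensor, and in doing so we may change $[q_t]$ by any $O(t^\infty)$ amount. We then add $x\rho(x)a(t,y)q$. This does not change the metric on $\T$, and adds $\frac n2N(x)a$ to the left side of \eqref{scalar}. A suitable $a=O(t^\infty)$ therefore corrects $f$. This proves the existence and sufficiency statements in (a).

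Now let $g_1,g_2$ be approximate developments with the same $(h,k,\omega,\tilde\Phi,f)$. Extend them smoothly, and let $\Psi_i$ be the map giving the Gaussian coordinates of $g_i$ relative to $\tilde\Sigma$. The metrics $(\Psi_i)_*g_i$ agree to infinite order on $\Sigma$. The maps $\Psi_i|_\T$ solve \eqref{formal} for these metrics, so they agree to infinite order on $S$. Hence $\Psi=\Psi_2^{-1}\circ\Psi_1$ fixes $\Sigma$, satisfies $\Psi^*g_2-g_1=O(t^\infty)$, and differs on $\T$ from the identity by $O(t^\infty)$. We remove this difference by an $O(t^\infty)$ change of $\Psi$, using $\exp$ and $\rho$ as above. This proves (b) and the necessity in (a).

For (c), extend the data by a fixed continuous linear extension operator. Each Taylor coefficient above then converges in $C^\infty$ as $j\to\infty$. In particular it is bounded, so the cutoffs in Borel's lemma can be taken independent of $j$. The sums and the subsequent corrections then converge.
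\end{proof}

\subsection{The reduced equations}\label{sub:red}

In the rest of this section $\Sigma$ is compact, and $\bar g$ is an approximate development of $\mathcal D$. Extend $\bar g$ to small negative $t$. Then replace its value at time $t$ by its value at time $\hat t(t)$, where $\hat t$ is a smooth function with small range, equal to $t$ near $0$ and constant on each of $t\le-1$, $t\ge1$. This gives a Lorentzian metric $\bar g$ on $M=\R\times\Sigma$, with bounded derivatives. Its $t$-slices are spacelike and, after shrinking the collar, the level sets of $x$ are timelike. From now on $\T=\R\times S$, and $\sigma,f$ are the quantities induced by $\bar g$. For small $t\geq0$ they represent the given data. We write $\bar D$ for the connection of $\bar g$.

For a metric $g$ close to $\bar g$ we use the following frame in the collar. The vector $N$ is the unit normal to the level sets of $x$, with $N(x)>0$. The vectors $e_A$ are a local orthonormal frame of the level sets of $(t,x)$. The vector $u$ is the future unit normal to $N$ and the $e_A$. On the level sets of $x$ the induced metric is $-\theta^2+q$, with $\theta=-g(u,\cdot)$, and we put
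\[
\Pi_g=-z\theta^2+q .
\]
This tensor spans the tangent line to the class \eqref{class}. Bars denote the same objects for $\bar g$.

We first make the condition on the induced metric linear. For a small symmetric $2$-tensor $U$, let $s=\frac1nU(\bar e_A,\bar e_A)$ and
\[
g(U)=\bar g+U-\rho(x)\big((1+s)^z-1-zs\big)\bar\theta^2,\qquad J(U)=\frac{\partial g}{\partial U}.
\]
On each fibre, $U\mapsto g(U)$ is a diffeomorphism near $0$. For $z=0$ it is $\bar g+U$. Let $\D$ be the bundle over $\T$ of those $U$ whose restriction to $T\T$ is a multiple of $\Pi_{\bar g}$. If $U|_{T\T}=s\Pi_{\bar g}$, then $g(U)$ induces $-(1+s)^z\bar\theta^2+(1+s)\bar q$. Hence $g(U)$ induces a metric in $[\sigma]$ exactly when $U|_\T\in\D$. Differentiating in $s$, we also see that
\begin{equation}\label{JD}
J(Z)\D=\{H: H|_{T\T}\in\R\,\Pi_{g(Z)}\}\qquad\text{for small }Z\in\D .
\end{equation}

As in \cite{KRSW}, we use the wave gauge relative to a background, and impose the gauge condition on $\T$. Let $V^\nu=g^{\alpha\beta}(\Gamma^\nu_{\alpha\beta}-\bar\Gamma^\nu_{\alpha\beta})$. The reduced problem is
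\begin{equation}\label{reduced}
\Ric(g)-\kappa g-\tfrac12\mathcal L_Vg=0,\qquad\text{with}\quad U\in\D,\quad V=0,\quad \eqref{scalar}\quad\text{on }\T,
\end{equation}
for $g=g(U)$ and $U=O(t^\infty)$. The left side of the first equation is $-\frac12g^{\alpha\beta}\bar D_\alpha\bar D_\beta g$ plus a function of $(g,\bar Dg)$. For a tensor $K_{\nu\alpha\beta}$ symmetric in its last two indices, put
\begin{equation}\label{frakB}
\mathfrak B(g;K)=\Big(g^{\alpha\beta}\big(K_{\alpha\beta\nu}-\tfrac12K_{\nu\alpha\beta}\big),\ \ (e_A^\alpha e_A^\beta-\mu u^\alpha u^\beta)N^\nu\big(\tfrac12K_{\nu\alpha\beta}-K_{\alpha\beta\nu}\big)\Big).
\end{equation}
The first entry of $\mathfrak B(g;\bar Dg)$ is $V_\nu$. Since $\chi(X,X')=-g(N,D_XX')$, the formula for $D-\bar D$ shows that the second entry differs from the left side of \eqref{scalar} by a pointwise function of $g$. Define the linear operators
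\[
P_ZU=g(Z)^{\alpha\beta}\bar D_\alpha\bar D_\beta U,\qquad B_ZU=\mathfrak B\big(g(Z);J(Z)\bar DU\big),
\]
and let $E=\Ric(\bar g)-\kappa\bar g=O(t^\infty)$. Then \eqref{reduced} becomes
\begin{equation}\label{reduced2}
P_UU=\mathcal N(U,\bar DU)+2J(U)^{-1}E,\qquad\text{with}\quad U\in\D,\quad B_UU=\mathcal M(U)\quad\text{on }\T .
\end{equation}
Here $\mathcal N,\mathcal M$ are smooth functions, also of the base point. They vanish at $U=0$, $\bar DU=0$, because $\bar g$ satisfies the boundary conditions and has $V=0$.

\subsection{The boundary conditions in an adapted frame}

Let $Z$ be small with $Z|_\T\in\D$, let $g=g(Z)$, and put $H=J(Z)U$. We take components in the frame of $g$, with the index $0$ standing for $u$. Let $p=n+\mu z$ and define, throughout the collar,
\begin{gather*}
v=\tfrac12(H_{NN}+H_{00}-H_{AA}),\qquad \varrho=p^{-1}(H_{AA}-\mu H_{00}),\qquad w_0=H_{N0},\qquad w_A=H_{NA},\\
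Y=(Y_1,Y_2)^T=\big(v+n\varrho,\ v+(n-1+z)\varrho\big)^T .
\end{gather*}
Let $U_D$ be a set of independent components of the restriction of $H-\varrho\Pi_g$ to the level sets of $x$. Since $z\ne1$, the map $U\mapsto(U_D,Y,w)$ is a linear isomorphism at each point. With the frame vectors acting as derivations on scalars, write
\[
\Delta=e_Ae_A,\qquad \Box=-u^2+N^2+\Delta,\qquad \dv w=e_Aw_A .
\]
In the new variables $P_Z$ is $\Box$, acting on each component, plus first order terms. For a constant $2\times2$ matrix $\sM$, define $W=(W_0,W_A,W_Y)$ by
\begin{equation}\label{W}
W_0=Nw_0-uY_1,\qquad W_A=Nw_A-e_AY_2,\qquad W_Y=NY-\sM\begin{pmatrix}uw_0\\ \dv w\end{pmatrix}.
\end{equation}
We call $\sM$ \emph{admissible} if
\[
\pi_\sM(X)=\det\big((X-1)I-\sM\operatorname{diag}(X,1)\big)
\]
has degree two and has two distinct roots in $(0,1)$. An admissible matrix is invertible, because $\det\sM=\pi_\sM(1)$. Its transpose is admissible, because $\pi_{\sM^T}=\pi_\sM$.

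\begin{lemma}\label{lem:normal}
The condition $U|_\T\in\D$ is equivalent to $U_D=0$ on $\T$. When it holds, $B_ZU$ is an invertible linear combination of the components of $W$, plus terms of order zero in $U$, where
\[
\sM=\begin{pmatrix}1&n\\1&n-1+z\end{pmatrix}\begin{pmatrix}1&-1\\-2\mu/p&2/p\end{pmatrix}.
\]
Under \eqref{param}, this matrix is admissible.
\end{lemma}

\begin{proof}
If $H|_{T\T}=a\Pi_g$, then $\varrho=a$. So the first claim follows from \eqref{JD}. Up to terms of order zero, the $N$, $u$, $e_A$ components of the first entry of \eqref{frakB}, and the second entry, are
\begin{align*}
&Nv-uw_0+\dv w,\\
&Nw_0-u(v+H_{AA})+e_AH_{0A},\\
&Nw_A-e_A(v-H_{00}+H_{BB})+e_BH_{AB}-uH_{0A},\\
&\tfrac p2N\varrho+\mu uw_0-\dv w .
\end{align*}
On $\T$ we have $H_{00}=-z\varrho$, $H_{0A}=0$ and $H_{AB}=\varrho\delta_{AB}$, and these identities may be differentiated along $u$ and $e_A$. The second and third lines are therefore $W_0$ and $W_A$. The first line and $2/p$ times the fourth, multiplied by the first factor of $\sM$, give $W_Y$.

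Conjugating $(X-1)I-\sM\operatorname{diag}(X,1)$ by the first factor of $\sM$, we find
\[
\pi_\sM(X)=\det\begin{pmatrix}0&n-1+z-nX\\ \frac2p(\mu X-1)&*\end{pmatrix}=\frac2p\big(nX-(n-1+z)\big)(\mu X-1).
\]
By \eqref{param}, the two roots are distinct and lie in $(0,1)$.
\end{proof}

\begin{remark}
The first root is the squared speed of the wave equation which the Gauss equation on $\T$ imposes on $\Omega$. The second belongs to the wave equation which \eqref{scalar} imposes on a normal displacement of $\T$. Boundary equations of these two kinds are used in \cite{AAIII} and \cite{FN}. For conformal--mean curvature data, both roots equal $1$.
\end{remark}

\section{Local existence}\label{sec:ex}

We first reduce parts (i) and (ii) of Theorem \ref{main} to compact $\Sigma$, using an artificial boundary as in \cite{FS}. By \cite{CB}, the interior of $\Sigma$ has a development $g_1$, which in Gaussian coordinates is unique near $\Sigma$. Let $\Sigma'=\{-3\varepsilon\le x\le0\}$. The hypersurface $\{x=-3\varepsilon\}$ is timelike for $g_1$ and inherits boundary data from it. Together with $\mathcal D$, these form a data set on $\Sigma'$. It satisfies the corner conditions if $\mathcal D$ does, since by Proposition \ref{prop:corner}(a) they concern each boundary component separately. Let $g_2$ be a development of this data set. After a diffeomorphism fixing $\Sigma'$ and $\T$, it is in Gaussian form over $\{-2\varepsilon<x<-\varepsilon\}$. There it agrees with $g_1$ near $\Sigma$, so the two metrics patch to a development of $\mathcal D$.

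For uniqueness, put two developments of $\mathcal D$ in Gaussian form outside $\{x>-\varepsilon\}$, by diffeomorphisms fixing $\Sigma$ and $\T$. They then agree there near $\Sigma$. Over $\Sigma'$ they are developments of the same data set, so they are related by an isometry fixing $\Sigma'$ and its timelike boundary. This isometry preserves Gaussian coordinates. It is therefore the identity over $\{x<-2\varepsilon\}$, and extends by the identity.

From now on $\Sigma$ is compact, and we use the notation of Subsection \ref{sub:red}.

\subsection{Energy estimates in a half-space}

We work on $\{(t,y,x)\in\R\times\R^n\times\R:x\le0\}$, with a frame $u,e_A,N$ whose coefficients have bounded derivatives of all orders and form a uniformly invertible matrix. We assume that
\begin{equation}\label{frame}
u(x)=e_A(x)=0,\qquad N(x)=1,\qquad e_A(t)=0,\qquad u(t)\ge|N(t)|+c_0
\end{equation}
for some $c_0>0$. The frame of Section \ref{sec:fram} has these properties after division by $N(x)$. This division multiplies $\Box$ and $W$ by positive functions, up to lower order terms. Note that $\Box=\partial_x^2+T_1\partial_x+T_2$. Here and below, $T_j$ denotes an operator of order $j$ in the tangential variables $(t,y)$.

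For $\lambda\ge1$, let $\la\varphi,\psi\ra=\int e^{-2\lambda t}\varphi\psi$, with norm $\|\cdot\|_0$. Let $\la\cdot,\cdot\ra_\partial$ and $|\cdot|_0$ be the same on $\{x=0\}$. Put
\[
\Lambda^r=e^{\lambda t}(\lambda^2-\partial_t^2-\partial_y^2)^{r/2}e^{-\lambda t},\qquad |\varphi|_r=|\Lambda^r\varphi|_0,\qquad \|\varphi\|_m^2=\sum_{|\beta|\le m}\lambda^{2(m-|\beta|)}\|\partial^\beta\varphi\|_0^2 .
\]
We write $H^m$ and $H^r(\partial)$ for the corresponding weighted spaces. The following standard facts hold uniformly in $\lambda$. We have $\lambda\|\varphi\|_{m-1}\le\|\varphi\|_m$ and $|\varphi|_{m-1/2}\lesssim\|\varphi\|_m$. The operator $\Lambda^r$ is symmetric for both pairings. Its commutator with a function has order $r-1$, with bounds depending on finitely many derivatives of the function. Constants in $\lesssim$ never depend on $\lambda$, which is always taken large.

\begin{lemma}\label{lem:scalar}
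Let $L=-u^2+c^2\Delta$ with $c>0$, and let $Q=\Lambda^{1/2}u\Lambda^{1/2}$. For scalar functions in $\bigcap_mH^m$:
\begin{enumerate}
\item[(a)] $\lambda\|\varphi\|_1\lesssim\|\Box\varphi\|_0+|N\varphi|_{1/2}$, and the last term can be omitted if $\varphi=0$ on the boundary.
\item[(b)] $\lambda\|\Lambda\varphi\|_0\lesssim\|L\varphi\|_0$ and $\lambda|\varphi|_{3/2}^2\lesssim|\la L\varphi,Q\varphi\ra_\partial|$.
\item[(c)] If $c<1$, then $\|\varphi\|_2\lesssim\|\Box\varphi\|_0+\|L\varphi\|_0+|\varphi|_{3/2}$.
\item[(d)] $\|\varphi\|_2\lesssim\|\Box\varphi\|_0+\|N\varphi\|_1+\min(\|u^2\varphi\|_0,\|\Delta\varphi\|_0)$.
\item[(e)] If $\zeta=0$ on the boundary, then
\[
|\la N\zeta,Q\varphi\ra_\partial|\lesssim\|\Box\zeta\|_0\|\varphi\|_2+\|\zeta\|_1\big(\|\Box\varphi\|_1+\lambda\|\varphi\|_2\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Integration by parts gives
\begin{align*}
-\la\Box\varphi,u\varphi\ra={}&\lambda\int e^{-2\lambda t}\Big[u(t)\big((u\varphi)^2+(N\varphi)^2+e_A\varphi\,e_A\varphi\big)-2N(t)\,u\varphi\,N\varphi\Big]\\
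&-\la N\varphi,u\varphi\ra_\partial+O(\|\varphi\|_1^2).
\end{align*}
By \eqref{frame} and $\lambda\|\varphi\|_0\le\|\partial_t\varphi\|_0$, the first term on the right is at least a constant times $\lambda\|\varphi\|_1^2$. The boundary term vanishes if $\varphi=0$ there. In general it is at most $|N\varphi|_{1/2}|u\varphi|_{-1/2}\lesssim|N\varphi|_{1/2}\|\varphi\|_1$.

(b) The same computation on a level set of $x$ gives $\lambda|\varphi|_1^2\lesssim-\la L\varphi,u\varphi\ra$ on that level set. Integrating in $x$ gives the first inequality. For the second, apply this on $\{x=0\}$ to $\Lambda^{1/2}\varphi$. The commutator $[L,\Lambda^{1/2}]$ has order $3/2$, so it contributes $O(|\varphi|_{3/2}^2)$, which is absorbed.

(c) Choose $1<\tau<c^{-2}$. Then
\[
\Box-\tau L=(\tau-1)u^2+N^2+(1-\tau c^2)\Delta
\]
is uniformly elliptic in all the variables. The $H^2$ estimate for its Dirichlet problem, applied to $e^{-\lambda t}\varphi$, gives
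\[
\|\varphi\|_2\lesssim\|\Box\varphi\|_0+\|L\varphi\|_0+|\varphi|_{3/2}+\lambda\|\Lambda\varphi\|_0+\lambda\|\partial_x\varphi\|_0 .
\]
The fourth term is controlled by (b). For the fifth, interpolation on the half-line and (b) give
\[
\lambda^2\|\partial_x\varphi\|_0^2\lesssim\|\partial_x^2\varphi\|_0\,\lambda^2\|\varphi\|_0\lesssim\|\varphi\|_2\|L\varphi\|_0 .
\]

(d) Since $-u^2+\Delta=\Box-N^2$, the right side controls both $\|u^2\varphi\|_0$ and $\|\Delta\varphi\|_0$. By (b) with $c=1$, it controls $\lambda\|\Lambda\varphi\|_0$. As $u^2+\Delta$ is elliptic on the level sets of $x$, it then controls $\|\Lambda^2\varphi\|_0$. The derivatives containing $\partial_x=N+T_1$ are recovered from $\|N\varphi\|_1$.

(e) Put $\Theta=Q\varphi$, so that $\|\Theta\|_0\lesssim\|\varphi\|_2$. Since $\zeta$ vanishes on the boundary, Green's identity reads
\[
\la N\zeta,\Theta\ra_\partial=\la\Box\zeta,\Theta\ra-\la\zeta,(\Box+\lambda D_1+\lambda^2D_0)\Theta\ra ,
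\]
where $D_j$ is a differential operator of order $j$ with coefficients bounded uniformly in $\lambda$. The first term is at most $\|\Box\zeta\|_0\|\Theta\|_0$. After one more integration by parts, the terms with $D_1$ and $D_0$ are $\lesssim\lambda\|\zeta\|_1\|\Theta\|_0$. Finally, $\Box\Theta=Q\Box\varphi+T_3\varphi+T_2\partial_x\varphi$. Moving one factor of $\Lambda$ onto $\zeta$, we get $|\la\zeta,\Box\Theta\ra|\lesssim\|\Lambda\zeta\|_0(\|\Box\varphi\|_1+\|\varphi\|_2)$.
\end{proof}

In the next two propositions $U$ stands for the vector $(U_D,Y,w)$, the matrix $\sM$ is admissible, and $W$ is given by \eqref{W}.

\begin{proposition}\label{prop:model}
For $\lambda\ge\lambda_0$ and all $U\in H^3$ with $U_D=0$ on the boundary,
\begin{equation}\label{basic}
\lambda\|U\|_2\le C\big(\|\Box U\|_1+|W|_{3/2}\big).
\end{equation}
The constants $\lambda_0,C$ depend only on $\sM$, on $c_0$, and on bounds for finitely many derivatives of the frame and its inverse. The estimate persists, for larger $\lambda_0$, if we add to $\Box$ and $W$ operators which are bounded uniformly in $\lambda$ from $H^2$ to $H^1$ and to $H^{3/2}(\partial)$, respectively.
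\end{proposition}

\begin{proof}
The last assertion follows from \eqref{basic} by absorption. By density we may take $U\in\bigcap_mH^m$. We may also assume that $W=0$ on the boundary. Indeed, let $U'$ have $U'_D=0$ and remaining components $xe^{x\Lambda}(W|_{x=0})$. It vanishes on the boundary and has the same boundary value of $W$ as $U$. Moreover $\|\Box U'\|_1+\lambda\|U'\|_2\lesssim\|U'\|_3\lesssim|W|_{3/2}$, so we can subtract it. Put
\[
K=\|\Box U\|_1+\|U\|_2,\qquad\text{so that}\qquad \|\Box U\|_0+\|U\|_1\lesssim K/\lambda .
\]
We write $O(\partial U)$ for a first order differential operator applied to $U$.

\emph{Step 1: Dirichlet and Neumann quantities.} Let $\mathcal C_{AB}=e_Aw_B-e_Bw_A$. Both $W$ and $\mathcal C$ are of the form $O(\partial U)$, and $\Box$ is scalar. Hence $\|\Box W\|_0+\|\Box\mathcal C\|_0\lesssim K$. On the boundary, $W=0$ and
\[
N\mathcal C_{AB}=[e_A,e_B]Y_2+O(\partial U)=O(\partial U),
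\]
so $|N\mathcal C|_{1/2}\lesssim K$. We apply Lemma \ref{lem:scalar}(a) to $W$, to $\mathcal C$, and to $\lambda U_D$, $\partial_tU_D$, $\partial_yU_D$. Recovering $\partial_x^2U_D$ from $\Box U_D$, we obtain
\begin{equation}\label{step1}
\|W\|_1+\|\mathcal C\|_1+\|U_D\|_2\lesssim K/\lambda .
\end{equation}

\emph{Step 2: the surface waves.} Apply $N$ to the definition of $W_Y$. Substitute $Nw_0=uY_1+W_0$, $Nw_A=e_AY_2+W_A$ and $N^2Y=\Box Y+u^2Y-\Delta Y$. This gives, in the whole half-space,
\begin{equation}\label{surface}
\sM_0u^2Y-\sM_1\Delta Y=NW_Y+\sM\begin{pmatrix}uW_0\\e_AW_A\end{pmatrix}-\Box Y+O(\partial U),
\end{equation}
where $\sM_0=I-\sM\operatorname{diag}(1,0)$ and $\sM_1=I+\sM\operatorname{diag}(0,1)$. Now $\det(X\sM_0-\sM_1)=\pi_\sM(X)$. So $\sM_0$ is invertible, and $\sM_0^{-1}\sM_1$ has distinct eigenvalues $c_1^2,c_2^2\in(0,1)$. Let $\xi_1,\xi_2$ be corresponding left eigenvectors, and put
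\[
\varphi_i=\xi_iY,\qquad \zeta_i=-\xi_i\sM_0^{-1}W_Y,\qquad L_i=-u^2+c_i^2\Delta .
\]
By \eqref{surface}, $L_i\varphi_i-N\zeta_i$ is a linear combination of $uW_0$, $e_AW_A$, $\Box Y$ and $O(\partial U)$. The first two of these vanish on the boundary. With \eqref{step1} and the trace inequality, we conclude that
\begin{equation}\label{step2}
\|L_i\varphi_i\|_0\lesssim K/\lambda,\qquad |L_i\varphi_i-N\zeta_i|_{1/2}\lesssim K .
\end{equation}

\emph{Step 3: the boundary values of $Y$.} We use Lemma \ref{lem:scalar}(b), then \eqref{step2}, then Lemma \ref{lem:scalar}(e) and Step 1:
\begin{align*}
\lambda|\varphi_i|_{3/2}^2&\lesssim K|\varphi_i|_{3/2}+|\la N\zeta_i,Q\varphi_i\ra_\partial|\\
&\lesssim K\|U\|_2+\frac K\lambda\big(K+\lambda\|U\|_2\big).
\end{align*}
Thus $|\varphi_i|_{3/2}\lesssim R$, where $R^2=K^2/\lambda^2+K\|U\|_2/\lambda$.

\emph{Step 4: the interior.} Since $c_i<1$, Lemma \ref{lem:scalar}(c) and \eqref{step2} give $\|\varphi_i\|_2\lesssim R$. Hence $\|Y\|_2\lesssim R$. By \eqref{W}, \eqref{step1} and the invertibility of $\sM$,
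\[
\|Nw\|_1+\|uw_0\|_1+\|\dv w\|_1\lesssim R .
\]
In particular $\|u^2w_0\|_0\lesssim R$. Also $\Delta w_B=e_B\dv w+e_A\mathcal C_{AB}+O(\partial U)$, so $\|\Delta w_B\|_0\lesssim R$. Lemma \ref{lem:scalar}(d) now gives $\|w\|_2\lesssim R$.

Altogether $\|U\|_2^2\lesssim K^2/\lambda^2+K\|U\|_2/\lambda$, and therefore $\lambda\|U\|_2\lesssim K$. For large $\lambda$, the term $\|U\|_2$ in $K$ is absorbed.
\end{proof}

\subsection{The linear problem}

We obtain solutions by the classical duality method. As in \cite{FS}, the point is that the adjoint boundary conditions have the same form as the original ones.

\begin{proposition}\label{prop:solve}
Let $m\ge3$, and let $\lambda$ be large depending on $m$. For $F\in H^{m-1}$ and $G\in H^{m-1/2}(\partial)$, there is a unique $U\in H^m$ with $\Box U=F$ and with $U_D=0$, $W=G$ on the boundary. It satisfies
\begin{equation}\label{higher}
\lambda\|U\|_m\lesssim\|F\|_{m-1}+|G|_{m-1/2}.
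\end{equation}
\end{proposition}

\begin{proof}
Uniqueness follows from \eqref{basic}. For real $r$, conjugation by $\Lambda^r$ changes $\Box$ by $T_1+T_0\partial_x$ and $W$ by $T_0$. It preserves the condition $U_D=0$. So, for $\lambda$ large depending on $r$, Proposition \ref{prop:model} gives
\begin{equation}\label{shifted}
\lambda\|\Lambda^rU\|_2\lesssim\|\Lambda^r\Box U\|_1+|W|_{r+3/2}.
\end{equation}
Taking $r=m-2$ and recovering the higher $x$-derivatives from the equation, we get \eqref{higher} for solutions in $H^{m+1}$. The lift $xe^{x\Lambda}G$ reduces the problem to $G=0$. By \eqref{higher} and density, it then suffices to find a solution in $H^{m+1}$ when $F$ is smooth with compact support.

Let $(\cdot,\cdot)$ be the unweighted $L^2$ pairing, and $\Box^*$ the formal adjoint of $\Box$. It differs from $\Box$ by first order terms. Write $U=(U_D,U')$ and $W=NU'-\mathcal SU'$, where $\mathcal S$ is tangential. For a test function $\psi=(\psi_D,\psi')$ with $\psi_D=0$ on the boundary, Green's identity is
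\begin{equation}\label{green}
(\Box U,\psi)-(U,\Box^*\psi)=\int_{x=0}W\cdot\psi'-U_D\cdot N\psi_D-U'\cdot(N\psi'-\mathcal S^*\psi'-a\psi'),
\end{equation}
for a certain function $a$. Let $\mathcal V$ be the space of smooth compactly supported $\psi$ with $\psi_D=0$ and $N\psi'=\mathcal S^*\psi'+a\psi'$ on the boundary. Writing $\psi'=(Y^*,w^*)$, the second condition reads, up to terms of order zero,
\[
NY^*=-\begin{pmatrix}uw_0^*\\ \dv w^*\end{pmatrix},\qquad Nw_0^*=-u(\sM^TY^*)_1,\qquad Nw_A^*=-e_A(\sM^TY^*)_2 .
\]
Replace $t,u$ by $-t,-u$, and take $(-\sM^TY^*,-w_0^*,w_A^*)$ as new unknowns. These conditions then become $W=0$ for the admissible matrix $\sM^T$. Hence \eqref{shifted} holds for the adjoint problem, with the weight $e^{\lambda t}$ in place of $e^{-\lambda t}$.

Use this estimate with the exponent $-r$, where $r=m+2$. It bounds $|(F,\psi)|$, for $\psi\in\mathcal V$, by a constant times $\|\Lambda^{-r}\Box^*\psi\|_1$, taken with the reversed weight. By the Hahn--Banach and Riesz theorems there are $U_0,U_1$ with $\Lambda^{r-1}U_0,\Lambda^rU_1\in H^0$ and
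\[
(F,\psi)=(U_0,\Box^*\psi)+(U_1,\partial_x\Box^*\psi),\qquad\psi\in\mathcal V .
\]
In $\{x<0\}$, the distribution $U=U_0-\partial_xU_1$ solves $\Box U=F$, and $\Lambda^rU\in H^{-1}$. Since $\partial_x^2U=F-T_1\partial_xU-T_2U$, tangential derivatives can be exchanged one at a time for normal ones \cite[Appendix B.2]{Ho}. Thus $U\in H^{r-1}=H^{m+1}$.

It follows that $\partial_xU_1\in H^0$, so $U_1$ has a trace. Integrating by parts and using \eqref{green}, we get
\[
\int_{x=0}U_1\cdot\Box^*\psi=\int_{x=0}W\cdot\psi'-U_D\cdot N\psi_D,\qquad\psi\in\mathcal V .
\]
The boundary values of $\partial_x^2\psi$, $\psi'$ and $N\psi_D$ can be prescribed freely. Varying the first alone shows that the trace of $U_1$ vanishes. Varying the others then gives $W=0$ and $U_D=0$.
\end{proof}

We return to $M=\R\times\Sigma$. The weighted norms are defined there by a finite atlas of $\Sigma$ and a partition of unity $\psi_j$. Given an integer $l\ge3$ and $\delta_0>0$, call a smooth symmetric tensor $Z$ a \emph{coefficient} if it is supported in $\{0\le t\le2\}$, $Z|_\T\in\D$ and $\|Z\|_{C^l}\le\delta_0$.

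\begin{proposition}\label{prop:linear}
There are $l$, $\delta_0$, $C$ and numbers $\lambda_m$, depending only on $\bar g$ and on $n,z,\mu$, such that the following hold for every coefficient $Z$.
\begin{enumerate}
\item[(a)] For $\lambda\ge\lambda_2$ and $U\in H^3$ with $U|_\T\in\D$,
\[
\lambda\|U\|_2\le C\big(\|P_ZU\|_1+|B_ZU|_{3/2}\big).
\]
For larger $\lambda$, the same holds after adding lower order terms with smooth coefficients whose derivatives are bounded.
\item[(b)] Let $F,G$ be smooth, compactly supported and zero for $t\le0$. Then $P_ZU=F$, $U|_\T\in\D$, $B_ZU=G$ has a smooth solution which vanishes for $t\le0$ and belongs to $H^m$ for all $m$ and $\lambda\ge\lambda_m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tilde\psi_j$ be supported in the $j$-th chart and equal to $1$ near $\operatorname{supp}\psi_j$. In a boundary chart, Lemma \ref{lem:normal} turns $(P_Z,B_Z)$ into $(\Box,W)$, up to lower order terms. To extend the frame to the half-space, compose its coefficients with a smooth map of the spatial half-space into the chart, equal to the identity near $\operatorname{supp}\tilde\psi_j$ and constant outside a compact set. The conditions \eqref{frame} are pointwise, so they persist. In an interior chart we extend the metric in the same way. There we have a wave equation without boundary, for which the analogues of Propositions \ref{prop:model} and \ref{prop:solve} are classical. Commutators with $\psi_j$ are of lower order. Summing the estimates for $\psi_jU$ therefore gives (a), provided $l$ is large enough for Proposition \ref{prop:model} and $\delta_0$ is small.

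For (b), fix $m\ge3$. Let $\mathcal R_j$ be the solution operator in the $j$-th chart, and $\mathcal R=\sum\tilde\psi_j\mathcal R_j\psi_j$. By \eqref{higher}, $(P_Z,B_Z)\mathcal R=I+O(\lambda^{-1})$ on $H^{m-1}\times H^{m-1/2}(\T)$. A Neumann series gives a solution $U^\lambda\in H^m$ for $\lambda\ge\lambda(m,Z)$.

This solution does not depend on $\lambda$. Indeed, let $\lambda\le\lambda'\le\lambda+1$, and let $\varpi(t)>0$ be smooth, equal to $1$ for $t\le0$ and to $e^{-t}$ for $t\ge1$. Then $\varpi(U^\lambda-U^{\lambda'})$ lies in $H^3$ for the weight $\lambda$. It solves a homogeneous problem with fixed lower order terms, so it vanishes by (a). By (a) again, $U=U^\lambda$ does not depend on $m$, and hence is smooth. As $\lambda\to\infty$, the right side of (a) tends to zero, because $F$ and $G$ vanish for $t\le0$. This forces $U=0$ for $t\le0$.

Finally, multiply $U$ by a cutoff equal to $0$ for $t\le2$ and to $1$ for $t\ge3$. The product solves a problem of the same kind with $Z=0$. By uniqueness it lies in $H^m$ for $\lambda\ge\lambda(m,0)$, and so does $U$.
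\end{proof}

\subsection{The iteration}

We follow the usual scheme for quasilinear boundary problems with solutions vanishing in the past, as in \cite{Me}. The Moser inequalities hold in the weighted norms, uniformly in $\lambda$:
\begin{equation}\label{moser}
\begin{gathered}
\lambda^{m-|\beta|-|\beta'|}\|\partial^\beta\varphi\,\partial^{\beta'}\psi\|_0\lesssim\|\varphi\|_{L^\infty}\|\psi\|_m+\|\psi\|_{L^\infty}\|\varphi\|_m,\qquad|\beta|+|\beta'|\le m,\\
\|\mathcal G(\varphi)\|_m\le C(\|\varphi\|_{L^\infty})\|\varphi\|_m\qquad\text{if $\mathcal G$ is smooth and }\mathcal G(0)=0 .
\end{gathered}
\end{equation}
To see this, apply the unweighted inequalities, rescaled, on cubes of side $1/\lambda$, where the weight is comparable to a constant, and sum. If $\varphi$ is supported in $\{0\le t\le2\}$, the supremum of $\psi$ is needed only on $M'=[-1,3]\times\Sigma$.

\begin{lemma}\label{lem:tame}
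For $m\ge2$ there are $C_m,\lambda_m$ such that, for every coefficient $Z$, all $\lambda\ge\lambda_m$ and all $U\in H^{m+1}$ with $U|_\T\in\D$,
\[
\lambda\|U\|_m\le C_m\big(\|P_ZU\|_{m-1}+|B_ZU|_{m-1/2}+\|U\|_{C^2(M')}\|Z\|_m\big).
\]
\end{lemma}

\begin{proof}
In boundary charts, trivialise the bundle so that $\D$ is a constant subspace. Apply Proposition \ref{prop:linear}(a) to $\lambda^{m-2-|\beta|}\partial^\beta(\psi_jU)$, $|\beta|\le m-2$, where $\partial^\beta$ is tangential in boundary charts and arbitrary in interior charts.

We estimate the commutators with $P_Z$ in $H^1$, and those with $B_Z$ in $H^2$ of the collar, which controls $H^{3/2}(\T)$. Write each coefficient $a$ of these operators as its value at $Z=0$, which has bounded derivatives, plus a function vanishing at $Z=0$. In the terms coming from the principal parts, at least one derivative falls on $a$. For $P_Z$ we apply \eqref{moser} to the pair $(\partial a,\partial^2U)$ at order $m-2$. For $B_Z$ we apply it to $(\partial a,\partial U)$ at order $m-1$. The lower order terms are treated in the same way. All commutators are thus bounded by a constant times
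\[
A=\|U\|_m+\|U\|_{C^2(M')}\|Z\|_m .
\]

It remains to estimate the derivatives with more than two factors $\partial_x$. We do this by induction on their number, differentiating $P_ZU$ at most $m-2$ times and solving for the term with $g^{xx}\partial_x^2U$. By \eqref{moser}, the errors are $\lesssim\|P_ZU\|_{m-2}+A/\lambda$. For large $\lambda$, the term $\|U\|_m$ in $A$ is absorbed.
\end{proof}

\begin{proposition}\label{prop:exist}
For some $T>0$, the system \eqref{reduced2} has a smooth solution on $[0,T]\times\Sigma$ with $U=O(t^\infty)$.
\end{proposition}

\begin{proof}
Let $\eta(t)$ be a cutoff equal to $1$ for $t\le1$ and to $0$ for $t\ge2$. For $0<T\le1$, put $E_T=\eta(t/T)E$ for $t\ge0$, and $E_T=0$ for $t<0$. Since $E=O(t^\infty)$, the tensor $E_T$ is smooth and tends to $0$ in every $C^m$ as $T\to0$. We assume $\|E_T\|_{C^1}\le1$. Set $U^0=0$ and $Z^j=\eta U^j$. As long as $Z^j$ is a coefficient, Proposition \ref{prop:linear}(b) defines $U^{j+1}$ by
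\[
P_{Z^j}U^{j+1}=\mathcal N(Z^j,\bar DZ^j)+2J(Z^j)^{-1}E_T,\qquad U^{j+1}|_\T\in\D,\qquad B_{Z^j}U^{j+1}=\mathcal M(Z^j).
\]
After increasing $C_m$ and $\lambda_m$, Lemma \ref{lem:tame}, \eqref{moser} and the trace inequality give
\begin{equation}\label{iter}
\lambda\|U^{j+1}\|_m\le C_m\big(\|U^j\|_m+\|E_T\|_{m-1}+\|U^{j+1}\|_{C^2(M')}\|U^j\|_m\big),\qquad\lambda\ge\lambda_m .
\end{equation}

Fix $m_0>l+(n+2)/2$, and fix $\lambda\ge\max(\lambda_{m_0},4C_{m_0})$. By Sobolev's inequality, $\|U\|_{C^l(M')}\le C_\lambda\|U\|_{m_0}$. Choose $\varepsilon$ so small that $C_{m_0}C_\lambda\varepsilon\le\lambda/2$, and that $\|U\|_{m_0}\le\varepsilon$ implies $\|U\|_{C^l(M')}\le1$ and $\|\eta U\|_{C^l}\le\delta_0$ for $U$ vanishing in $\{t\le0\}$. Then choose $T$ with $\|E_T\|_{m_0-1}\le\varepsilon$. If $\|U^j\|_{m_0}\le\varepsilon$, the last term of \eqref{iter} is absorbed, and $\|U^{j+1}\|_{m_0}\le4C_{m_0}\varepsilon/\lambda\le\varepsilon$. By induction all the iterates are defined, and $\|U^j\|_{C^l(M')}\le1$.

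Now keep $T$ fixed and let $m$ be arbitrary. For $\lambda\ge\max(\lambda_m,4C_m)$, \eqref{iter} gives
\[
\|U^{j+1}\|_m\le\tfrac12\|U^j\|_m+\|E_T\|_{m-1}.
\]
Hence the iterates are bounded in $C^\infty$ on compact sets. Subtract two consecutive systems and use the bound in $C^3(M')$. Proposition \ref{prop:linear}(a) gives $\lambda\|U^{j+1}-U^j\|_2\le C\|U^j-U^{j-1}\|_2$, with $C$ independent of $\lambda$ and $j$. So the sequence converges in $H^2$ for large $\lambda$, and hence in $C^\infty$ on compact sets.

The limit $U$ vanishes for $t\le0$, and $\eta U$ is a coefficient. For $0\le t\le T$ we have $\eta U=U$ and $E_T=E$, so $U$ solves \eqref{reduced2} there.
\end{proof}

\section{Vanishing of the gauge vector: Solution to the EVE}\label{sec:EVE}

\begin{proof}[Proof of Theorem \ref{main}(i)]
A development is an approximate development, so the corner conditions are necessary. Conversely, let $U$ be given by Proposition \ref{prop:exist}, with $T$ so small that the modification of $\bar g$ in Subsection \ref{sub:red} does not affect $[0,T]$. Put $g=g(U)$. Since $g-\bar g=O(t^\infty)$, this metric induces $(h,k,\omega)$. By \eqref{reduced} it induces $[\sigma]$ and $f$, and it satisfies $\Ric(g)-\kappa g=\frac12\mathcal L_Vg$. The contracted Bianchi identity then gives
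\[
D^\alpha D_\alpha V_\beta+\Ric(g)_{\alpha\beta}V^\alpha=0\quad\text{on }[0,T]\times\Sigma .
\]
We have $V=0$ on $\T$ by \eqref{reduced}, and $V=O(t^\infty)$ because $V$ vanishes for $\bar g$. The energy estimate for the Dirichlet problem, with a timelike multiplier tangent to $\T$, shows that $V=0$. Thus $g$ solves \eqref{EVE}.
\end{proof}

\section{Geometric uniqueness and stability}\label{sec:uniq}

Let $U$ and $T$ be as in the previous section.

\begin{lemma}\label{lem:uniq}
Let $U'=O(t^\infty)$ be a smooth solution of \eqref{reduced2} on $[0,T']\times\Sigma$, with $T'\le T$ and $\|U'\|_{C^0}\le\delta_0$. Then $U'=U$ there.
\end{lemma}

\begin{proof}
Extend $U'$ by zero to $t<0$. Let $T''<T'$, and let $H$ be the product of $U-U'$ with a cutoff equal to $1$ for $t\le T''$ and to $0$ near $T'$. Subtracting the two systems, we see that $H|_\T\in\D$ and that $H$ solves a linear problem for $(P_{\eta U},B_{\eta U})$ with additional lower order terms. These terms can be taken smooth and compactly supported, and the sources are supported in $\{t\ge T''\}$. Proposition \ref{prop:linear}(a) gives $\|H\|_2\le C\lambda e^{-\lambda T''}$ for all large $\lambda$. Hence $H=0$ for $t<T''$.
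\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
It suffices to compare an arbitrary development $g'$ with $g(U)$. By Proposition \ref{prop:corner}(b) we may assume that $g'-\bar g=O(t^\infty)$. Extend $\bar g$ slightly across $\T$. We look for a wave map $\Psi$ from $g'$ to $\bar g$ of the form $\Psi(p)=\overline{\exp}_p\,\Xi(p)$, with $\Xi=0$ on $\T$ and $\Xi=O(t^\infty)$.

This is a semilinear system of wave equations for $\Xi$, with homogeneous Dirichlet conditions. Its source at $\Xi=0$ is the tension field of the identity, which is $O(t^\infty)$. It therefore has a smooth solution for a short time. This is classical, and is also the case of Section \ref{sec:ex} in which only the components $U_D$ are present.

The map $\Psi$ is the identity on $\Sigma$ and $\T$, and is $C^1$-close to the identity for small $t$. Hence it is a diffeomorphism between neighbourhoods of $\Sigma$ in $[0,\infty)\times\Sigma$. The metric $g''=\Psi_*g'$ is again a development of $\mathcal D$, since the data are unchanged by diffeomorphisms fixing $\Sigma$ and $\T$. It satisfies $g''-\bar g=O(t^\infty)$. The identity is a wave map from $g''$ to $\bar g$, which means that $V=0$ for $g''$. So, for small $t$, we have $g''=g(U')$ with $U'=O(t^\infty)$ a solution of \eqref{reduced2}. By Lemma \ref{lem:uniq}, $g''=g(U)$ near $\Sigma$.
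\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Take $\bar g_j\to\bar g$ from Proposition \ref{prop:corner}(c), and extend them to $M$ with the same extension operator and the same function $\hat t$. Each constant in \eqref{iter} depends on finitely many derivatives of the background and on its nondegeneracy, so it is uniform for large $j$. The convergence $E_T\to0$ is also uniform in $j$. Hence Proposition \ref{prop:exist} gives solutions $U_j$ on a common slab $[0,T]\times\Sigma$, bounded in $C^\infty$. Every subsequential limit is $O(t^\infty)$, is bounded by $\delta_0$, and solves \eqref{reduced2} for $\bar g$. By Lemma \ref{lem:uniq} it equals $U$. Thus $U_j\to U$ in $C^\infty$, and the corresponding developments converge.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $z=0$ and $\Phi=1$. An isometry taking $\Sigma$ to $\Sigma'$ maps the timelike boundary to the timelike boundary, and its geodesics normal to $S$ to those normal to $S'$. It therefore identifies the canonical data.

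Conversely, extend the geodesic parametrisation of the boundary to a product structure on a neighbourhood of $\Sigma$. This exhibits each solution as a development of its canonical data. If the data are identified by a diffeomorphism, Theorem \ref{main}(ii) gives the isometry.

Finally, in a development with $\Phi=1$ the induced metric is $-dt^2+\Omega^2q_t$, for which the $t$-lines are unit speed geodesics normal to $S$. Its canonical data are thus the given ones, and the last assertion follows from Theorem \ref{main}(i).
\end{proof}

\end{document}
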